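\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{proposition}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Kn}{\mathcal{K}^n_o}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\grass}{\mathcal{G}}
\newcommand{\cC}{\mathrm{C}}
\newcommand{\cc}{\mathrm{c}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\rk}{rk}
\newcommand{\va}{{\boldsymbol a}}
\newcommand{\vb}{{\boldsymbol b}}
\newcommand{\ve}{{\boldsymbol e}}
\newcommand{\vg}{{\boldsymbol g}}
\newcommand{\vt}{{\boldsymbol t}}
\newcommand{\vu}{{\boldsymbol u}}
\newcommand{\vv}{{\boldsymbol v}}
\newcommand{\vw}{{\boldsymbol w}}
\newcommand{\vx}{{\boldsymbol x}}
\newcommand{\vy}{{\boldsymbol y}}
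\newcommand{\vnull}{{\boldsymbol 0}}

\begin{document}

\title{Packing minima and Minkowski reduced bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classical estimates for the ratio between the length of the $i$th vector of a Minkowski reduced lattice basis and the $i$th successive minimum grow exponentially with $i$. We determine the true worst-case order of this ratio: it is $i$ for the Euclidean norm and $i^2$ for arbitrary norms. In particular, a bound conjectured by Sch\"urmann fails in large dimensions.

Moreover, we prove that the orthogonality defect of a Minkowski reduced basis in dimension $n$ is at most $(\cC n)^{n/2}$. This replaces a bound of order $e^{O(n^2)}$ and is optimal up to the constant $\cC$. The proofs combine a sieve over the primes with the chain of lattice projections behind the packing minima of Henk, Schymura \& Xue (2021).
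\end{abstract}

\maketitle

\section{Introduction}

We write $\Kn$ for the family of origin-symmetric convex bodies in $\R^n$ and $\Lat^n$ for the family of lattices of full rank in $\R^n$. A body $K\in\Kn$ is the unit ball of a norm $\|\cdot\|_K$. The Euclidean norm is denoted by $|\cdot|$ and its unit ball by $B_n$. For $\Lambda\in\Lat^n$, the \emph{$i$th successive minimum} $\lambda_i(K,\Lambda)$ is the least $\lambda>0$ for which $\lambda K\cap\Lambda$ spans a subspace of dimension at least $i$. Throughout, $\cc$ and $\cC$ stand for positive absolute constants, whose values may change from line to line.

Lattice vectors that attain the successive minima need not generate the lattice. Minkowski's reduction theory~\cite{Min} therefore imposes this requirement at each step. A basis $\vb_1,\dots,\vb_n$ of $\Lambda$ is \emph{Minkowski reduced} with respect to $K$ if each $\vb_i$ has least norm among all $\vu\in\Lambda$ for which $\vb_1,\dots,\vb_{i-1},\vu$ is part of a basis of $\Lambda$. A basic problem of the theory is how long such a basis can be. Mahler~\cite{Mah} and Weyl~\cite{Wey} obtained
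\begin{equation}\label{eq:mahlerweyl}
\|\vb_i\|_K\leq (3/2)^{i-1}\,\lambda_i(K,\Lambda),
\end{equation}
and for $K=B_n$, van der Waerden~\cite{vdW} gave the estimate
\begin{equation}\label{eq:vdw}
|\vb_i|^2\leq (5/4)^{i-4}\,\lambda_i(B_n,\Lambda)^2,\quad\text{ for } i\geq4.
\end{equation}
Sch\"urmann~\cite{Sch} conjectured that the factor in~\eqref{eq:vdw} can be replaced by $i/4$, which Regavim~\cite{Reg} confirmed for $i=6,7$. To our knowledge, no subexponential bound has been proved for large $i$. For Korkine-Zolotarev reduced bases, in contrast, Lagarias, Lenstra \& Schnorr~\cite{LLS} established the factor $(i+3)/4$. General background can be found in~\cite{GL}.

Our bounds are naturally expressed through the \emph{packing minima} of Henk, Schymura \& Xue~\cite{HSX} (see also~\cite{HHX}). Let $\grass(\Lambda,k)$ be the set of $k$-dimensional subspaces spanned by points of $\Lambda$, and let $\cdot|L^\perp$ denote the orthogonal projection along $L$. We put
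\[
\rho_i(K,\Lambda)=\max\left\{\lambda_1(K|L^\perp,\Lambda|L^\perp):L\in\grass(\Lambda,n-i)\right\}.
\]
The maximum exists by~\cite[Lem.~2.1]{HSX}, and our normalization differs from the one in~\cite{HSX} by a factor of two. We shall use the running maxima
\[
\sigma_i(K,\Lambda)=\max_{1\leq j\leq i}\rho_{n-j+1}(K,\Lambda)\leq\lambda_i(K,\Lambda),
\]
where the inequality follows from~\cite[Prop.~1.1]{HSX}. Our first result makes both~\eqref{eq:mahlerweyl} and~\eqref{eq:vdw} polynomial.

\begin{theo}\label{thm:length}
Let $K\in\Kn$, $\Lambda\in\Lat^n$, and let $\vb_1,\dots,\vb_n$ be a Minkowski reduced basis. Then, for $1\leq i\leq n$,
\[
\|\vb_i\|_K\leq \cC\, i^2\,\sigma_i(K,\Lambda)\leq \cC\, i^2\,\lambda_i(K,\Lambda).
\]
If $K=B_n$, then $|\vb_i|\leq \cC\, i\,\sigma_i(B_n,\Lambda)\leq \cC\, i\,\lambda_i(B_n,\Lambda)$.
\end{theo}

Neither exponent can be lowered.

\begin{theo}\label{thm:examples}
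Let $n$ be sufficiently large.
\begin{enumerate}[label=\roman*)]
\item Some $\Lambda\in\Lat^n$ has a Minkowski reduced basis with respect to $B_n$ such that $|\vb_n|\geq \cc\, n\,\lambda_n(B_n,\Lambda)$.
\item For some $K\in\Kn$ and $\Lambda\in\Lat^n$ there is a Minkowski reduced basis such that $\|\vb_n\|_K\geq \cc\, n^2\,\lambda_n(K,\Lambda)$.
\end{enumerate}
\end{theo}

\noindent Thus the best factor in~\eqref{eq:vdw} has order $i^2$, and the bound $i/4$ does not hold in large dimensions.

The second classical quantity is the product of the lengths. In the Euclidean case, the statement that $\prod_i|\vb_i|/\det(\Lambda)$ is bounded in terms of $n$ is Minkowski's \emph{fundamental inequality} for reduced quadratic forms. Minkowski's 2nd Theorem and~\eqref{eq:vdw} give the bound $e^{O(n^2)}$, whereas the Minkowski-Hlawka theorem shows that no bound below $(\cc n)^{n/2}$ is possible. We close this gap. Let $\ell(K)=\E\|G\|_K$, where $G$ is a standard Gaussian vector in $\R^n$.

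\begin{theo}\label{thm:product}
Let $K\in\Kn$, $\Lambda\in\Lat^n$, and let $\vb_1,\dots,\vb_n$ be a Minkowski reduced basis. Then
\begin{equation}\label{eq:product}
\prod_{i=1}^n\|\vb_i\|_K\leq \big(\cC\,\ell(K)\big)^n\det(\Lambda).
\end{equation}
In particular,
\begin{align}
\prod_{i=1}^n|\vb_i|&\leq (\cC n)^{n/2}\det(\Lambda), &&\text{if }K=B_n,\text{ and}\label{eq:product-ball}\\
\prod_{i=1}^n\|\vb_i\|_K&\leq \big(\cC\log(n+1)\big)^n\,\frac{\det(\Lambda)}{\vol(K)}, &&\text{for general }K.\label{eq:product-general}
\end{align}
\end{theo}

We are not aware of an earlier proof that even one basis satisfies these bounds. The estimate in~\cite{LLS} for Korkine-Zolotarev bases gives $(\cC n)^n$ in~\eqref{eq:product-ball}, and the classical basis with $\|\vb_i\|_K\leq\max\{1,i/2\}\lambda_i(K,\Lambda)$ gives $2\cdot n!$ in~\eqref{eq:product-general}. We do not know whether the logarithm in~\eqref{eq:product-general} is needed.

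A lattice vector is excluded as a candidate for $\vb_i$ exactly if it is divisible by some prime modulo $\vb_1,\dots,\vb_{i-1}$. We therefore look for short vectors by sieving, and this requires a bound on the number of primes that can interfere. Here we use the main idea of~\cite{HSX}: one projects repeatedly along shortest vectors, and counts lattice points in the resulting quotients by means of residue classes. In~\cite{HSX} this bounds the number of lattice points in a convex body. We apply it to parallelepipeds, so that it bounds the index of a sublattice, and hence the number of its prime divisors.

Three further tools are borrowed. Keeping a list of bad primes while vectors are added one at a time is a device from the theory of random integer matrices (cf.~\cite{NP,NW}). Lemma~\ref{lem:box} is a variant of an observation of Odlyzko~\cite{Odl}. The use of Gaussian measures on lattices follows Banaszczyk~\cite{Ban}.

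Section~\ref{sect:flag} collects what we need about projections. In Section~\ref{sect:sieve} we set up the sieve and deduce Theorem~\ref{thm:length}, and Section~\ref{sect:product} contains the proof of Theorem~\ref{thm:product}. The lattices of Theorem~\ref{thm:examples} are constructed in the final section.

\section{Projections along shortest vectors}\label{sect:flag}

\noindent Until the end of Section~\ref{sect:product}, we fix $K\in\Kn$, $\Lambda\in\Lat^n$ and a Minkowski reduced basis $\vb_1,\dots,\vb_n$. We abbreviate $\|\cdot\|=\|\cdot\|_K$, $\beta_i=\|\vb_i\|$, $\sigma_i=\sigma_i(K,\Lambda)$ and $\Lambda_i=\Z\vb_1+\ldots+\Z\vb_i$. Since $\vb_{i+1}$ is a candidate for $\vb_i$, we have $\beta_1\leq\ldots\leq\beta_n$.

Starting from $F_0=\{\vnull\}$, we define a flag of lattice planes. Given $F_{j-1}$, let
\[
\kappa_j=\lambda_1(K|F_{j-1}^\perp,\Lambda|F_{j-1}^\perp),
\]
choose $\vg_j\in\Lambda$ whose projection attains this minimum, and set $F_j=F_{j-1}+\R\vg_j$. Then $\vg_1,\dots,\vg_j$ is a basis of $\Lambda\cap F_j$. We also choose $\tilde\vg_j\in\vg_j+F_{j-1}$ with $\|\tilde\vg_j\|=\kappa_j$. For $K=B_n$, the $\tilde\vg_j$ are pairwise orthogonal. The two systems are related in a triangular way:
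\begin{equation}\label{eq:triangular}
\sum_{j=1}^N z_j\vg_j=\sum_{j=1}^N\xi_j\tilde\vg_j,\quad\text{where $\xi_j-z_j$ depends only on } z_{j+1},\dots,z_N.
\end{equation}
The first lemma is the argument of~\cite[Sect.~4]{HSX} in the form in which we use it.

\begin{lemma}\label{lem:flag}
For $1\leq j\leq n$, we have $\sigma_j=\max\{\kappa_1,\dots,\kappa_j\}$. Moreover, every $\vx\in\Lambda$ with $\|\vx\|<\sigma_j$ lies in $F_{j-1}$.
\end{lemma}

\begin{proof}
By definition, $\kappa_l\leq\rho_{n-l+1}(K,\Lambda)$. Conversely, let $L\in\grass(\Lambda,l-1)$, and let $k\leq l$ be the first index with $\vg_k\notin L$. Then $F_{k-1}\subseteq L$, so that $\tilde\vg_k|L^\perp=\vg_k|L^\perp$ is a non-zero point of $\Lambda|L^\perp$ in $\kappa_k K|L^\perp$. This proves the identity. If $\vx\in\Lambda\setminus F_{j-1}$, then $\vx|F_{l-1}^\perp\neq\vnull$ for all $l\leq j$, and thus $\|\vx\|\geq\kappa_l$ for these $l$.
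\end{proof}

Next, we record the recursion behind~\eqref{eq:mahlerweyl} and~\eqref{eq:vdw}, written for packing minima.

\begin{lemma}\label{lem:recursion}
Let $1\leq i\leq n$ and $\tau_i=\max_{j\leq i}2^{i-j}\sigma_j$.
\begin{enumerate}[label=\roman*)]
\item We have $\beta_i\leq\sigma_i+\frac12\sum_{j<i}\beta_j$. If $K=B_n$, then $\beta_i^2\leq\sigma_i^2+\frac14\sum_{j<i}\beta_j^2$.
\item We have $\sigma_i\leq\beta_i\leq2^i\sigma_i$ and $[\sigma_i,\beta_i]\subseteq\bigcup_{j\leq i}[\tau_j,2\tau_j]$.
\end{enumerate}
\end{lemma}

\begin{proof}
i): Let $L=\lin\Lambda_{i-1}$. A shortest non-zero vector of $\Lambda|L^\perp$ is primitive, so each of its preimages in $\Lambda$ is a candidate for $\vb_i$. It is the projection of a point $\vy$ with $\|\vy\|\leq\sigma_i$, and one of the preimages has the form $\vy+\sum_{j<i}\eta_j\vb_j$ with $|\eta_j|\leq\frac12$. For $K=B_n$, we take $\vy\in L^\perp$ and round along the Gram-Schmidt vectors of $\vb_1,\dots,\vb_{i-1}$ instead.

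ii): Clearly, $\sigma_i\leq\lambda_i(K,\Lambda)\leq\beta_i$. Since $\tau_j\leq2^{j-i}\tau_i$ for $j\leq i$, part~i) gives $\beta_i\leq2\tau_i\leq2^i\sigma_i$ by induction. Finally, $\tau_1=\sigma_1$ and $\tau_i=\max\{\sigma_i,2\tau_{i-1}\}$, whence $[\sigma_i,2\tau_i]\subseteq[\sigma_{i-1},2\tau_{i-1}]\cup[\tau_i,2\tau_i]$.
\end{proof}

For a subgroup $\Gamma\subseteq\Lambda$ and a prime $p$, let $\rk_p\Gamma$ be the dimension of the image of $\Gamma$ in the $\F_p$-vector space $\Lambda/p\Lambda$. It is at most the rank $\rk\Gamma$. We call $p$ \emph{singular} for $\Gamma$ if $\rk_p\Gamma<\rk\Gamma$. By the elementary divisor theorem, the singular primes are the prime divisors of the index $[\Lambda\cap\lin\Gamma:\Gamma]$.

\begin{lemma}\label{lem:index}
Let $1\leq j\leq n$, $r>0$ and $d\geq1$. Let $\Gamma$ be generated by $\Lambda\cap F_{j-1}$ and some points of $\Lambda\cap(rK+F_{j-1})$, and assume that $\rk\Gamma\leq j-1+d$. Then $\Gamma$ has at most $d\log_2(1+dr/\kappa_j)$ singular primes.
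\end{lemma}

\begin{proof}
We project along $F_{j-1}$, which does not change the index. Let $\Lambda'$ be the projection of $\Lambda\cap\lin\Gamma$, and let $e\leq d$ be its rank. Among the projected generators we pick $e$ linearly independent ones. The index is at most the number of points of $\Lambda'$ in the half-open parallelepiped that they span. Two such points differ by a vector in $dr\,K|F_{j-1}^\perp$. For $q=\lfloor1+dr/\kappa_j\rfloor$ we have $dr/q<\kappa_j$, and so they are incongruent modulo $q\Lambda'$. Hence, the index is at most $q^d$.
\end{proof}

\section{A sieve for primitive extensions}\label{sect:sieve}

\noindent We say that $\vu\in\Lambda$ \emph{extends} $\Lambda_i$ if $\vu\notin\Lambda_i+p\Lambda$ for every prime $p$. This means that $\vu$ is primitive in $\Lambda/\Lambda_i$, so $\beta_{i+1}$ is the least norm of a vector extending $\Lambda_i$. In this section we produce such vectors as short sums, and then prove Theorem~\ref{thm:length}.

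We begin with an elementary estimate. For integers $T\geq2$, $m\geq4$ and a finite set $P$ of primes,
\begin{equation}\label{eq:primesum}
\sum_{p\in P}\left(\frac{\lceil T/p\rceil}{T}\right)^m\leq\frac12+\frac{\#P}{T^m}.
\end{equation}
Indeed, the fraction equals $1/T$ for $p\geq T$. It is at most $\min\{2/3,2/p\}$ for $p<T$, and $2(2/3)^4+\sum_{p\geq5}(2/p)^4<1/2$.

\begin{lemma}\label{lem:sieve}
Let $0\leq i<n$, let $m,\omega\geq1$ be integers, and let $U\subseteq\Lambda$ have the following two properties.
\begin{enumerate}[label=\alph*)]
\item Every group generated by $\Lambda_i$ and at most $m$ points of $U$ has at most $\omega$ singular primes.
\item For every subgroup $\Gamma\subseteq\Lambda$ of rank at most $i+m$ and every set $P$ of at most $\omega+1$ primes, $U$ is not contained in $\bigcup_{p\in P}(\Gamma+p\Lambda)$.
\end{enumerate}
Then there are $\vu_1,\dots,\vu_m\in U$ for which the following holds, where $k\geq1$ and $T\geq2$ are integers.
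\begin{enumerate}[label=\roman*)]
\item If $\binom mk>\omega$, then some sum of $k$ of the $\vu_j$ extends $\Lambda_i$.
\item If $m\geq5$ and $T^{m-1}>2\omega$, then $\sum_jt_j\vu_j$ extends $\Lambda_i$ for some $\vt\in\{1,\dots,T\}^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose the points one by one, such that $\Gamma_j=\Lambda_i+\Z\vu_1+\ldots+\Z\vu_j$ satisfies
\begin{equation}\label{eq:defect}
\rk\Gamma_j=i+j\quad\text{ and }\quad\rk_p\Gamma_j\geq i+j-1\ \text{ for all primes }p.
\end{equation}
This holds for $j=0$. Given $\Gamma_j$ with $j<m$, let $P$ consist of its singular primes and one further prime $p_0$. By a) and b), there is a $\vu_{j+1}\in U$ outside of $\Gamma_j+p\Lambda$ for all $p\in P$. Adding it increases $\rk_p$ for each $p\in P$. For $p_0$ this shows that the rank increases, and for the singular primes it preserves~\eqref{eq:defect}. All remaining primes satisfy $\rk_p\Gamma_{j+1}\geq\rk_p\Gamma_j=i+j$.

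For a prime $p$, let $N_p$ be the kernel of the linear map
\[
\F_p^m\to\Lambda/(\Lambda_i+p\Lambda),\qquad\vt\mapsto\sum_jt_j\vu_j.
\]
Its dimension is $i+m-\rk_p\Gamma_m$. By~\eqref{eq:defect} and a), it is a line for at most $\omega$ primes and trivial for all others. We need a $\vt\in\Z^m$ whose reduction lies in none of the $N_p$.

A line in $\F_p^m$ contains at most one non-zero $0/1$-vector, which gives~i). It also contains at most one vector with first coordinate $1$. Hence, it excludes at most the fraction $(\lceil T/p\rceil/T)^{m-1}$ of $\{1\}\times\{1,\dots,T\}^{m-1}$, and ii) follows from~\eqref{eq:primesum}.
\end{proof}

Suitable sets $U$ are provided by boxes adapted to the flag. For integers $1\leq N\leq n$ and $T\geq2$, let
\[
U_{N,T}=\Lambda\cap\Big\{\sum_{j=1}^N\xi_j\tilde\vg_j:-\frac T2\leq\xi_j<\frac T2\Big\}.
\]

\begin{lemma}\label{lem:box}
Let $\Gamma\subseteq\Lambda$ be a subgroup of rank at most $N-m$, and let $p$ be a prime. Then at most the fraction $(\lceil T/p\rceil/T)^m$ of $U_{N,T}$ lies in $\Gamma+p\Lambda$.
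\end{lemma}

\begin{proof}
By~\eqref{eq:triangular}, the points $\sum_jz_j\vg_j$ of $U_{N,T}$ are obtained by choosing $z_N,\dots,z_1$ in this order, each among $T$ consecutive integers that depend on the previous choices. The residues $(z_1,\dots,z_N)\in\F_p^N$ that belong to points of $\Gamma+p\Lambda$ form a subspace of codimension at least $m$. Writing its equations in echelon form, we find $m$ indices $j$ for which $z_j$ is determined modulo $p$ by $z_{j+1},\dots,z_N$. At each of these indices, at most $\lceil T/p\rceil$ of the $T$ choices remain.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
We fix $N\leq n$ and estimate $\beta_N$. By Lemma~\ref{lem:recursion}~ii), we may assume that $N$ exceeds a large absolute constant. Put $\vartheta=1/2$ if $K=B_n$, and $\vartheta=1$ otherwise. In view of Lemma~\ref{lem:flag},
\begin{equation}\label{eq:boxnorm}
\|\vu\|\leq\frac T2\,N^\vartheta\sigma_N\quad\text{ for all }\vu\in U_{N,T}.
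\end{equation}
We shall apply Lemma~\ref{lem:sieve} to $\Lambda_{i-1}$ and $U=U_{N,T}$, where $i\leq N-2m$, $\omega=N^4$, and
\[
(m,T)=\big(\lceil N^{1/4}\rceil,2\big)\quad\text{ or }\quad(m,T)=\big(34,\lceil N^{1/8}\rceil\big).
\]
For both pairs we have $T^{m-1}>2(\omega+1)$. So property b) follows from Lemma~\ref{lem:box} and~\eqref{eq:primesum}.

For property a), let $j\leq N$ be the largest index such that $j=1$ or $\sigma_j>2^N\sigma_{j-1}$. Then $\kappa_j=\sigma_j\geq2^{-N(N-1)}\sigma_N$. For $l<j$ we have $\beta_l\leq2^N\sigma_{j-1}<\sigma_j$, and thus $\Lambda_{j-1}=\Lambda\cap F_{j-1}$ by Lemma~\ref{lem:flag}. If $i<j$, then $\beta_i\leq\sigma_N$ and the bounds below hold anyway. If $i\geq j$, then each group in a) is generated by $\Lambda\cap F_{j-1}$ and vectors of norm at most $2^N\sigma_N$. By Lemma~\ref{lem:index}, it has at most $N\log_2(1+N2^{N^2})\leq\omega$ singular primes.

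For the first pair $(m,T)$ we use Lemma~\ref{lem:sieve}~i) with $k=17$, and for the second pair we use Lemma~\ref{lem:sieve}~ii). Together with~\eqref{eq:boxnorm}, this yields
\begin{align*}
\beta_i&\leq17\,N^\vartheta\sigma_N, &&\text{for }i\leq N-2\lceil N^{1/4}\rceil,\\
\beta_i&\leq\cC\,N^{\vartheta+1/4}\sigma_N, &&\text{for }i\leq N-68.
\end{align*}
Now let $S_i=\sigma_N^{1/\vartheta}+\sum_{l\leq i}\beta_l^{1/\vartheta}$. The two bounds give
\[
S_{N-68}\leq\cC\big(N\cdot N+N^{1/4}\cdot N^{3/2}\big)\sigma_N^{1/\vartheta}\leq\cC N^2\sigma_N^{1/\vartheta}.
\]
By Lemma~\ref{lem:recursion}~i), we have $S_{i+1}\leq2S_i$ for $i<N$. Therefore, $\beta_N^{1/\vartheta}\leq2^{68}S_{N-68}$, that is, $\beta_N\leq\cC N^{2\vartheta}\sigma_N$.
\end{proof}

\section{The fundamental inequality for reduced bases}\label{sect:product}

\noindent For Theorem~\ref{thm:product}, we replace the boxes $U_{N,T}$ by Gaussian measures. For a lattice coset $A\subseteq\R^n$, a lattice $\Gamma\in\Lat^n$ and $s>0$, let
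\[
\theta_A(s)=\sum_{\vx\in A}e^{-\pi|\vx|^2/s^2}\quad\text{ and }\quad\delta_\Gamma(s)=\log_2\frac{\theta_\Gamma(2s)}{\theta_\Gamma(s)}.
\]
Poisson summation gives (cf.~\cite{Ban})
\begin{equation}\label{eq:poisson}
\theta_{\Gamma+\vx}(s)\leq\theta_\Gamma(s)\quad\text{ and }\quad\theta_\Gamma(s)\geq s^n/\det(\Gamma).
\end{equation}
Regev \& Stephens-Davidowitz~\cite{RSD} proved that $\theta_{\Gamma+\vx}(s)/\theta_\Gamma(s)$ is non-decreasing in $s$, for every $\vx\in\R^n$. Summing over cosets, we see that
\begin{equation}\label{eq:monotone}
\theta_\Gamma(s)/\theta_{\Gamma'}(s)\ \text{ is non-decreasing in $s$, for $\Gamma'\subseteq\Gamma$ of finite index.}
\end{equation}
Since $\theta_\Gamma(s)=\theta_{2\Gamma}(2s)$, the function $\delta_\Gamma$ is non-decreasing with values in $[0,n]$. One may think of it as the dimension of $\Gamma$ at scale $s$. The next lemma shows that this dimension is visible modulo every prime.

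\begin{lemma}\label{lem:gauss}
Let $\Gamma'\subseteq\Lambda$ be a subgroup of rank at most $i$, let $p$ be a prime, and let $\Gamma=\Gamma'+p\Lambda$. Then, for $s>0$,
\[
\theta_\Gamma(2s)/\theta_\Lambda(2s)\leq2^{-(\delta_\Lambda(s)-i)/2}.
\]
\end{lemma}

\begin{proof}
Denote the left hand side by $2^{-a}$. The lattice $\Gamma$ is a union of at most $p^i$ cosets of $p\Lambda$. So for $t\leq2s$, we get from~\eqref{eq:poisson} and~\eqref{eq:monotone} that
\[
\theta_\Gamma(pt)\leq p^i\,\theta_\Lambda(t)\leq p^i\,2^a\,\theta_\Gamma(t).
\]
With $\psi(x)=\log_2\theta_\Gamma(2^xs)$ and $q=\log_2p\geq1$, the monotonicity of $\delta_\Gamma$ gives
\[
q\,\delta_\Gamma(s)\leq\int_0^q\big(\psi(x+1)-\psi(x)\big)dx=\int_0^1\big(\psi(x+q)-\psi(x)\big)dx\leq iq+a.
\]
Thus, $\delta_\Gamma(s)\leq i+a$. As $\theta_\Lambda(s)\geq\theta_\Gamma(s)$, we obtain $\delta_\Lambda(s)\leq a+\delta_\Gamma(s)\leq i+2a$.
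\end{proof}

Let $X_s$ be the random point of $\Lambda$ whose distribution is proportional to $e^{-\pi|\vx|^2/(2s)^2}$. Completing the square and using~\eqref{eq:poisson} shows that $\E\,e^{\langle\vy,X_s\rangle}\leq e^{s^2|\vy|^2/\pi}$ for all $\vy\in\R^n$. By Talagrand's comparison theorem~\cite{Tal}, every random vector with this property satisfies
\begin{equation}\label{eq:talagrand}
\E\|X_s\|\leq\cc_0\,\ell(K)\,s,
\end{equation}
where $\cc_0$ is an absolute constant. For $r>0$, we now define
\begin{gather*}
M(r)=\#\{i:\beta_i\leq r\},\qquad N(r)=\#\{i:\sigma_i\leq r\},\\
W(r)=\sum_{j=1}^n\min\{\sigma_j/r,\,r/\sigma_j\}^{1/20}.
\end{gather*}
Then $M(r)\leq N(r)$, and $W(r)$ is a weighted count of the $\sigma_j$ close to $r$. The main step is to show that $M(r)$ lags behind $\delta_\Lambda$ only by this local quantity.

\begin{proposition}\label{prop:lag}
Let $s>0$ and $r=16\,\cc_0\,\ell(K)\,s$.
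\begin{enumerate}[label=\roman*)]
\item If $M(r)=N(r)$, then $\delta_\Lambda(s)\leq M(r)+W(r)$.
\item In any case, $\delta_\Lambda(s)\leq M(r)+3W(r)+\cC$.
\end{enumerate}
\end{proposition}

In the proof we use Iwaniec's bound~\cite{Iwa} on Jacobsthal's function, in the following weakened form. If one residue class is prescribed for each of at most $\omega$ distinct primes, where $\omega\geq1$, then every interval of length $\cC\omega^3$ contains an integer that lies in none of these classes.

\begin{proof}
We drop the argument $r$ from $M$, $N$ and $W$.

i): We may assume that $N<n$. By Lemma~\ref{lem:flag}, \eqref{eq:talagrand} and Markov's inequality, $X_s\notin F_N$ has probability at most $\eta=r/(16\sigma_{N+1})\leq1/16$. Lemma~\ref{lem:gauss} with $\Gamma'=\Lambda\cap F_N$ gives $\delta_\Lambda(s)-N\leq-2\log_2(1-\eta)\leq4\eta\leq W$.

ii): Let $m=\lceil W\rceil+m_0$, where $m_0$ is a large absolute integer, and suppose that $\delta_\Lambda(s)\geq M+3m$. Then $M<n$. We shall find a vector of norm at most $r$ that extends $\Lambda_M$, which contradicts $\beta_{M+1}>r$.

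The set $U=\Lambda\cap\frac r8K$ contains $X_s$ with probability at least $1/2$. By Lemma~\ref{lem:gauss}, a set $\Gamma+p\Lambda$ with $\rk\Gamma\leq M+m$ contains $X_s$ with probability at most $2^{-m}$. Hence,
\begin{equation}\label{eq:nocover}
U\text{ is not covered by $m^7+1$ sets $\Gamma+p\Lambda$ with }\rk\Gamma\leq M+m.
\end{equation}
From now on we scale $K$ such that $r=1$. By Lemma~\ref{lem:flag}, both $\Lambda_M$ and $U$ lie in $F_N$.

We first count singular primes. Call a subgroup of $\Lambda\cap F_N$ \emph{$j$-bounded} if it is generated by $\Lambda\cap F_{j-1}$ and points of $K+F_{j-1}$. For $j\leq N$ and $d=N-j+1$, the definition of $W$ gives $d\leq W\sigma_j^{-1/20}\leq m\kappa_j^{-1/20}$. So by Lemma~\ref{lem:index}, the number of singular primes of a $j$-bounded group is at most
\[
d\log_2(1+d/\kappa_j)\leq\cC\,d^2\kappa_j^{-1/20}\leq m^3\kappa_j^{-3/20}=:\omega_j.
\]
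Let $f$ be the number of indices $j$ with $\sigma_j\leq m^{-22}$. Then every $(f+1)$-bounded group has at most $m^7$ singular primes. Indeed, if $f<N$, then $\kappa_{f+1}=\sigma_{f+1}>m^{-22}$, and if $f=N$, then the group equals $\Lambda\cap F_N$. For the indices up to $f$, we have
\begin{equation}\label{eq:cheap}
\sum_{j\leq f}\omega_j^3\kappa_j=m^9\sum_{j\leq f}\kappa_j^{11/20}\leq m^9\,m^{-11}\,W\leq\frac1m.
\end{equation}
Let $L=\lin\Lambda_M$.

\smallskip
\noindent\underline{Case 1:} $F_f\subseteq L$.

Every group generated by $\Lambda_M$ and points of $U$ is $(f+1)$-bounded. In view of~\eqref{eq:nocover}, we may apply Lemma~\ref{lem:sieve}~i) with $\omega=m^7$ and $k=8$. It provides a vector of norm at most $1$ that extends $\Lambda_M$.

\smallskip
\noindent\underline{Case 2:} $F_f\not\subseteq L$.

Let $h\leq f$ be the first index with $\vg_h\notin L$, and let $L'=L+\R\vg_h$. We write $\Gamma_p=\Lambda_M+p\Lambda$ and
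\[
P_j=\{p\text{ prime}:\vg_1,\dots,\vg_{j-1}\in\Gamma_p\},\qquad h\leq j\leq f+1.
\]
These sets decrease with $j$, and $P_h$ contains all primes. For $j>h$ and $p\in P_j$, the $j$-bounded group $\Lambda_M+(\Lambda\cap F_{j-1})$ has rank greater than $M$, while its $\rk_p$ equals $M$. Therefore, $\#P_j\leq\omega_j$ for $h<j\leq f$, and $\#P_{f+1}\leq m^7$.

By~\eqref{eq:nocover}, there is a $\vv_f\in U$ that lies neither in $(\Lambda\cap L')+2\Lambda$ nor in any $\Gamma_p$ with $p\in P_{f+1}$. In particular, $\vv_f\notin L'$. We now define $\vv_{j-1}=\vv_j+z_j\vg_j$ for $j=f,\dots,1$, choosing the integers $z_j$ such that, in the notation of~\eqref{eq:triangular},
\begin{itemize}
\item $|\xi_j|\leq\cC\omega_j^3$,
\item $\vv_{j-1}\notin\Gamma_p$ for all $p\in P_j\setminus P_{j+1}$, if $j\geq h$, and
\item $\vv_{j-1}\notin L'$, if $j>h$.
\end{itemize}
By~\eqref{eq:cheap}, the first condition keeps $\sum_j|\xi_j|\kappa_j$ below $1/2$.

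For $p\in P_j\setminus P_{j+1}$ we have $\vg_j\notin\Gamma_p$, so $p$ forbids at most one residue class of $z_j$. If $j>h$, there are at most $\omega_j$ such primes. Since $\vv_j\notin L'$, the third condition forbids at most one value of $z_j$, and we exclude it by a residue class modulo one more prime. Iwaniec's bound then yields a suitable $z_j$.

For $j=h$, we consider the group $\Lambda_M+\Z\vg_h+\Z\vv_h$, which has rank $M+2$. It is $h$-bounded, because $\Lambda\cap F_{h-1}\subseteq\Lambda_M$, and because $K+F_{h-1}$ contains $\vg_h$ as well as a point $\vv_h+z\vg_h$ with $|\xi_h|\leq1$. If a prime $p$ forbids some value of $z_h$, then $\rk_p$ of this group is at most $M+1$, so $p$ is singular. Hence, at most $\omega_h$ primes forbid anything, and Iwaniec's bound applies again. For $j<h$, we just take $|\xi_j|\leq1$.

The final vector $\vv_0=\vv_f+\sum_{j\leq f}\xi_j\tilde\vg_j$ has norm at most $\frac18+\frac12$. Given a prime $p$, let $j\leq f+1$ be the largest index with $p\in P_j$. Then $\vv_{j-1}\notin\Gamma_p$ and $\vv_0-\vv_{j-1}\in\Gamma_p$. So $\vv_0$ extends $\Lambda_M$.
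\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Let $R=16\,\cc_0\,\ell(K)$ and $r_k=2^kR$ for $k\in\Z$. Summing geometric series gives $\sum_kW(r_k)\leq\cC n$. If $M(r_k)<N(r_k)$, then $r_k\in[\sigma_i,\beta_i]$ for $i=M(r_k)+1$. By Lemma~\ref{lem:recursion}~ii), this happens for at most $2n$ values of $k$. Hence, for every integer $k_1$, Proposition~\ref{prop:lag} implies
\[
\sum_{k<k_1}\delta_\Lambda(2^k)\leq\sum_{k<k_1}M(r_k)+\cC n.
\]
The left hand side telescopes to $\log_2\theta_\Lambda(2^{k_1})$, which is at least $nk_1-\log_2\det(\Lambda)$ by~\eqref{eq:poisson}. For large $k_1$, the index $i$ contributes at most $k_1-\log_2(\beta_i/R)$ to the sum on the right. It follows that
\[
\sum_{i=1}^n\log_2(\beta_i/R)\leq\log_2\det(\Lambda)+\cC n,
\]
which is~\eqref{eq:product}. Since $\ell(B_n)\leq\sqrt n$, we also get~\eqref{eq:product-ball}.

Inequality~\eqref{eq:product-general} is unchanged if the same invertible linear map is applied to $K$, $\Lambda$ and the basis. By the theorems of Figiel \& Tomczak-Jaegermann and of Pisier (see~\cite[Ch.~3]{Pis}), we may thus assume that $\ell(K)\,\ell(K^\star)\leq\cC n\log(n+1)$, where $K^\star$ is the polar body. Urysohn's inequality gives $\vol(K)^{1/n}\leq\cC\,\ell(K^\star)/n$. So $\ell(K)\vol(K)^{1/n}\leq\cC\log(n+1)$, and~\eqref{eq:product-general} follows from~\eqref{eq:product}.
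\end{proof}

\section{Reduced bases with a long last vector}\label{sect:examples}

\noindent The examples for Theorem~\ref{thm:examples} are built in two steps. First, we find short integer vectors that can be completed to a basis only by a long one. Then, we add coordinates that make these vectors legitimate choices in Minkowski's procedure. We write $|\cdot|_1$ for the $\ell_1$-norm.

\begin{lemma}\label{lem:completion}
Let $k$ be sufficiently large. For each of the following two properties, there is a basis $\vx_1,\dots,\vx_{2k}$ of $\Z^{2k}$ that has this property and satisfies $|\vx_j|_1\leq3k$ for $j<2k$.
\begin{enumerate}[label=\roman*)]
\item The vectors $\vx_1,\dots,\vx_{2k-1}$ have entries in $\{0,\pm1\}$, and every $\vx$ that completes them to a basis satisfies $|\vx|\geq\cc k$.
\item Every $\vx$ that completes $\vx_1,\dots,\vx_{2k-1}$ to a basis satisfies $|\vx|_1\geq\cc k^2$.
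\end{enumerate}
\end{lemma}

\begin{proof}
We start with a matrix $A\in\Z^{k\times k}$ whose rows $\va_1,\dots,\va_k$ generate a lattice $\Gamma$ such that $\Z^k/\Gamma$ is cyclic of large order $D=|\det(A)|$.

For ii), let $A$ have the entry $k$ on the diagonal, the entry $1$ directly above it, and zeros elsewhere. Then $D=k^k$, and the quotient is cyclic since one minor of order $k-1$ equals $1$.

For i), consider a uniformly random $0/1$-matrix. By Nguyen \& Wood~\cite{NW}, the probability that the quotient is cyclic tends to a positive limit. By Tao \& Vu~\cite{TV}, a random $\pm1$-matrix of order $k+1$ has absolute determinant at least $\sqrt{(k+1)!}\,e^{-o(k)}$ with probability $1-o(1)$, and this absolute determinant is distributed like $2^kD$. So there is a $0/1$-matrix $A$ with cyclic quotient and $D\geq(\cc k)^{k/2}$.

In both cases $D\leq k^k$, and so the cyclic group has at least $D/(1+\log_2D)>2^{-k}D$ generators. Let $R=kD^{1/k}/(6e)$, so that $R\geq k$. Comparing volumes, the number of points of $\Z^k$ of $\ell_1$-norm at most $R$ does not exceed
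\[
(2R+k)^k/k!\leq(3eR/k)^k=2^{-k}D.
\]
Hence, some generator $\va+\Gamma$ consists of points of $\ell_1$-norm greater than $R$.

The rows $\va_1,\dots,\va_k,\va$ generate $\Z^k$. We can therefore append a column $(t_1,\dots,t_k,t)^\intercal$ and obtain a unimodular matrix. Subtracting an integer combination of the other columns, we achieve $|t_j|\leq|\va_j|_1$ for $j\leq k$, because $A$ is invertible. Choose $\vt_j\in\Z^k$ with coordinate sum $t_j$ and $|\vt_j|_1=|t_j|$. In case~i) we have $|t_j|\leq k$, and we take the entries of $\vt_j$ in $\{0,\pm1\}$. The vectors
\[
(\va_j,\vt_j),\ 1\leq j\leq k,\qquad(\vnull,\ve_j-\ve_{j+1}),\ 1\leq j<k,\qquad\vx_{2k}=(\va,t\ve_1)
\]
form a basis of $\Z^{2k}$, as one sees by summing the last $k$ coordinates. All but the last one have $\ell_1$-norm at most $2k+2$. If $\vx$ can replace $\vx_{2k}$, then its first $k$ coordinates form a point of $\pm\va+\Gamma$. Thus $|\vx|_1>R$ and $|\vx|>R/\sqrt k$, which gives both claims.
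\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Let $k=\lfloor n/502\rfloor$ and $l=n-2k\geq500k$. We write points of $\R^n$ as $(\vx,\vy)\in\R^{2k}\times\R^l$. For part~i) we use the Euclidean norm, and for part~ii) the norm $\max\{|\vx|_1,|\vy|_1\}$. Let $\vx_1,\dots,\vx_{2k}$ be the basis from the corresponding part of Lemma~\ref{lem:completion}.

We define a random homomorphism $\phi:\Z^{2k}\to\F_2^l$ by choosing all entries of the $\phi(\vx_j)$ independently. An entry equals $1$ with probability $1/4$ if $j<2k$, and with probability $1/2$ if $j=2k$. Call $\vx\in\Z^{2k}$ \emph{generic} if it is congruent modulo $2$ to none of $\vnull,\vx_1,\dots,\vx_{2k-1}$. For generic $\vx$, the entries of $\phi(\vx)$ are independent, and each equals $1$ with probability at least $3/8$. By Hoeffding's inequality, the Hamming weight $\mathrm{wt}(\phi(\vx))$ of a fixed class deviates from its mean by more than $l/24$ with probability at most $2e^{-l/288}$. There are $4^k$ classes, so we can fix $\phi$ such that
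\[
\frac{5l}{24}\leq\mathrm{wt}(\phi(\vx_j))\leq\frac{7l}{24}\ \text{ for }j<2k,\qquad\mathrm{wt}(\phi(\vx))\geq\frac l3\ \text{ for generic }\vx.
\]
Let $\Lambda$ be the lattice obtained from the graph of $\phi$ by Construction~A (cf.~\cite{CS}), that is,
\[
\Lambda=\{(\vx,\vy)\in\Z^{2k}\times\Z^l:\vy\equiv\phi(\vx)\bmod2\}.
\]
It contains $2\Z^n$, and each of its other points has at least $5l/24$ non-zero coordinates in $\vy$. So all successive minima equal $2$.

The vectors $\vb_i=(\vnull,2\ve_i)$, $1\leq i\leq l$, are shortest vectors of $\Lambda$, and they form a basis of the kernel of the surjection $\Lambda\to\Z^{2k}$, $(\vx,\vy)\mapsto\vx$. For $j<2k$, let $\vw_j=(\vx_j,\phi(\vx_j))$, where $\phi(\vx_j)$ is read as a $0/1$-vector. Then $\vb_1,\dots,\vb_l,\vw_1,\dots,\vw_{2k-1}$ is part of a basis of $\Lambda$. We relabel the $\vx_j$, $j<2k$, so that the norms of the $\vw_j$ are non-decreasing.

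Each $\vw_j$ is a shortest point of its class modulo $2\Z^n$. In case~i), this holds because its entries lie in $\{0,\pm1\}$, and here $|\vw_j|^2\leq2k+7l/24\leq l/3$. In case~ii), we have $|\vx_j|_1\leq3k\leq5l/24$, so the norm of $\vw_j$ equals $\mathrm{wt}(\phi(\vx_j))\leq l/3$. In both cases it also follows that no lattice point with generic $\vx$ is shorter than $\vw_j$.

Now let $(\vx,\vy)$ be a candidate for the vector following $\vb_1,\dots,\vb_l,\vw_1,\dots,\vw_{j-1}$. Then $\vx$ is congruent modulo $2$ to none of $\vnull,\vx_1,\dots,\vx_{j-1}$. So either $\vx$ is generic, or $(\vx,\vy)\in\vw_{j'}+2\Z^n$ for some $j'\geq j$. In neither case is $(\vx,\vy)$ shorter than $\vw_j$. Hence, setting $\vb_{l+j}=\vw_j$ and adding a shortest completing vector $\vb_n$, we obtain a Minkowski reduced basis.

The first $2k$ coordinates of $\vb_n$ complete $\vx_1,\dots,\vx_{2k-1}$ to a basis of $\Z^{2k}$. By Lemma~\ref{lem:completion}, the norm of $\vb_n$ is at least $\cc n$ in case~i), and at least $\cc n^2$ in case~ii).
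\end{proof}

\begin{thebibliography}{99}

\bibitem{Ban} W.~Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. \textbf{296} (1993), 625--635.

\bibitem{CS} J.~H. Conway and N.~J.~A. Sloane, \emph{Sphere packings, lattices and groups}, 3rd ed., Springer, 1999.

\bibitem{GL} P.~M. Gruber and C.~G. Lekkerkerker, \emph{Geometry of numbers}, 2nd ed., North-Holland, 1987.

\bibitem{HHX} M.~Han, M.~Henk, and F.~Xue, \emph{Packing minima of convex bodies}, arXiv:2601.13937 (2026).

\bibitem{HSX} M.~Henk, M.~Schymura, and F.~Xue, \emph{Packing minima and lattice points in convex bodies}, Mosc. J. Comb. Number Theory \textbf{10} (2021), 25--48.

\bibitem{Iwa} H.~Iwaniec, \emph{On the problem of Jacobsthal}, Demonstratio Math. \textbf{11} (1978), 225--231.

\bibitem{LLS} J.~C. Lagarias, H.~W. Lenstra, Jr., and C.~P. Schnorr, \emph{Korkin-Zolotarev bases and successive minima of a lattice and its reciprocal lattice}, Combinatorica \textbf{10} (1990), 333--348.

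\bibitem{Mah} K.~Mahler, \emph{On Minkowski's theory of reduction of positive definite quadratic forms}, Quart. J. Math. \textbf{9} (1938), 259--262.

\bibitem{Min} H.~Minkowski, \emph{Diskontinuit\"atsbereich f\"ur arithmetische \"Aquivalenz}, J. Reine Angew. Math. \textbf{129} (1905), 220--274.

\bibitem{NP} H.~H. Nguyen and E.~Paquette, \emph{Surjectivity of near-square random matrices}, Combin. Probab. Comput. \textbf{29} (2020), 267--292.

\bibitem{NW} H.~H. Nguyen and M.~M. Wood, \emph{Random integral matrices: universality of surjectivity and the cokernel}, Invent. Math. \textbf{228} (2022), 1--76.

\bibitem{Odl} A.~M. Odlyzko, \emph{On subspaces spanned by random selections of $\pm1$ vectors}, J. Combin. Theory Ser. A \textbf{47} (1988), 124--133.

\bibitem{Pis} G.~Pisier, \emph{The volume of convex bodies and Banach space geometry}, Cambridge University Press, 1989.

\bibitem{Reg} S.~Regavim, \emph{Minkowski bases, Korkin-Zolotarev bases and successive minima}, preprint (2021).

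\bibitem{RSD} O.~Regev and N.~Stephens-Davidowitz, \emph{An inequality for Gaussians on lattices}, SIAM J. Discrete Math. \textbf{31} (2017), 749--757.

\bibitem{Sch} A.~Sch\"urmann, \emph{Computational geometry of positive definite quadratic forms}, University Lecture Series, vol.~48, American Mathematical Society, 2009.

\bibitem{Tal} M.~Talagrand, \emph{Regularity of Gaussian processes}, Acta Math. \textbf{159} (1987), 99--149.

\bibitem{TV} T.~Tao and V.~Vu, \emph{On random $\pm1$ matrices: singularity and determinant}, Random Structures Algorithms \textbf{28} (2006), 1--23.

\bibitem{vdW} B.~L. van der Waerden, \emph{Die Reduktionstheorie der positiven quadratischen Formen}, Acta Math. \textbf{96} (1956), 265--309.

\bibitem{Wey} H.~Weyl, \emph{Theory of reduction for arithmetical equivalence}, Trans. Amer. Math. Soc. \textbf{48} (1940), 126--164.

\end{thebibliography}

\end{document}
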